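\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\vt}{\vartheta}
\newcommand{\DT}{\mathrm{DT}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Spectral networks and coupled BPS structures]{Spectral networks and coupled BPS structures of any degree: BPS spectrum and attractor flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

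\begin{document}

\begin{abstract}
For meromorphic spectral curves of arbitrary degree, we show that the rules of Gaiotto--Moore--Neitzke for spectral networks define a variation of BPS structures, and we prove the split attractor flow conjecture for it. On a Coulomb branch with general polar part, the BPS index of a class outside the kernel of the intersection pairing is a finite sum over attractor trees ending at nodal curves, as proposed by Denef and Kontsevich--Soibelman. All trees contribute with the same sign. Consequently these indices are integers whose sign is given by a spin structure, and they do not depend on how the family of curves is presented as a family of branched covers. For curves with generic poles over $\mathbb P^1$, we also deduce that the BPS structure is uncoupled exactly in genus zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares two procedures for attaching a BPS spectrum to a spectral curve. One counts finite webs in the \emph{spectral networks} drawn on the base curve. The other counts trees of \emph{attractor flow} lines in the moduli space of spectral curves, and uses only the periods. We will prove that, in every degree:
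\begin{enumerate}[(1)]
\item The rules for spectral networks have a unique solution, which gives a variation of BPS structures.
\item Its BPS indices are finite sums over attractor trees, in which all terms have the same sign.
\end{enumerate}
The second statement is the main result, and the first is needed to formulate it. We start with some background on both sides.

\subsection{BPS structures and spectral networks}
A BPS structure $(\Gamma,Z,\Omega)$ in the sense of \cite{Bri19} is a lattice $\Gamma$ with a skew pairing $\langle\cdot,\cdot\rangle$, a homomorphism $Z:\Gamma\to\mathbb C$, and an even function $\Omega:\Gamma\to\Q$. Classes with $\Omega(\gamma)\neq0$ are called \emph{active}, and must satisfy the support property $\|\gamma\|\le \mathrm{const}\cdot|Z(\gamma)|$. The structure is \emph{uncoupled} if the pairing vanishes on active classes.

Iwaki and Kidwai \cite{IK} computed the BPS structures of the degree two curves of hypergeometric type, and expressed the free energies of topological recursion through them. They conjectured the same formula for uncoupled structures in any degree. They observed that the BPS structure of a curve of degree $N\ge3$ had no rigorous definition, and asked which curves are uncoupled. They also hoped for a way to compute BPS indices without drawing networks, including in the coupled case.

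For $N=2$ the theory is well developed. The indices count saddle trajectories and ring domains, and they are Donaldson--Thomas invariants \cite{BS,Hai}. A proof of wall-crossing using only networks was given by Horn--M\"oller \cite{HM}. For $N\ge3$, Gaiotto--Moore--Neitzke \cite{GMN11,GMN12} gave an algorithm and a physical derivation of its properties. The existence of the network at a generic phase was studied in \cite{IKu}, and its relation to holomorphic curves in \cite{CN,ELPS}. For the categorical side see \cite{Smi,HKS}.

\subsection{Attractor flows}
Denef \cite{Den} proposed to compute a BPS index by moving in moduli space along the downward gradient flow of $|Z(\gamma)|$. Whenever the state decays, one follows each constituent along its own flow. Kontsevich--Soibelman \cite{KS13} formulated this for complex integrable systems, such as Hitchin systems, under finiteness assumptions. The expectation is that the resulting tree is finite, that each leaf is the vanishing cycle of a nodal curve, and that the outcome agrees with the count of webs. We refer to this as the \emph{split attractor flow conjecture}.

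Results of this kind exist for quivers \cite{AB}, for local $\mathbb P^2$ \cite{BDLP}, and for discs on elliptic K3 surfaces \cite{Lin}; see also \cite{Lu} for $N=2$. On a Hitchin base of large dimension there are two difficulties. A flow might escape to infinity, or it might decay infinitely often while approaching a very singular curve.

\subsection{Main results}
Let $X$ be a compact Riemann surface, and $C\subset X$ the complement of a non-empty finite set of punctures. Given $k$-differentials $\varphi_k$ which are meromorphic on $X$ and holomorphic on $C$, consider
\begin{equation}\label{eq:curve}
\Sigma=\Bigl\{P(\lambda):=\lambda^N+\sum_{k=1}^N\varphi_k\lambda^{N-k}=0\Bigr\}\subset T^*C,
\end{equation}
with local sheets $\lambda_1,\dots,\lambda_N$. We call $\Sigma$ \emph{admissible} if its discriminant has only simple zeros in $C$, and
\begin{equation}\label{eq:complete}
|\lambda_i-\lambda_j|\ge \mathrm{const}\cdot|dz/z|\qquad(i\ne j)
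\end{equation}
in a local coordinate $z$ at each puncture, with a positive constant. A holomorphic family of such curves is admissible if \eqref{eq:complete} holds locally uniformly in the parameters. We put $\Gamma=H_1(\Sigma,\Z)$ and $Z(\gamma)=\oint_\gamma\lambda$. Classes in the kernel of the intersection pairing are called \emph{flavour classes}.

\subsubsection*{\bf Network side}
\begin{thm}[Proposition \ref{prop:exist} and Theorem \ref{thm:bps}]\label{thm:A}
For every admissible spectral curve, the rules of Gaiotto--Moore--Neitzke have a unique solution. It defines a BPS structure $(\Gamma,Z,\Omega)$, all of whose active classes are carried by finite webs. In admissible families, $\Omega$ satisfies the Kontsevich--Soibelman wall-crossing formula.
\end{thm}

\subsubsection*{\bf Attractor side}
A \emph{Coulomb branch} $B$ is the affine space of curves \eqref{eq:curve} whose sheets have prescribed polar parts, with distinct leading coefficients; see \S\ref{sec:coulomb}. Where the attractor line of $\gamma$ meets a wall, at a point $b'$, the indices on the inner side of the wall define a quiver $Q_{b'}$ with one vertex for each BPS state (\S\ref{sec:wall}). A dimension vector $d$ of $Q_{b'}$ has a total dimension $|d|$, a class $[d]\in\Gamma$, and a Donaldson--Thomas invariant $\DT_d(Q_{b'})$.

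\begin{thm}[Theorem \ref{thm:attractor}]\label{thm:B}
Let $B$ be a general Coulomb branch. For almost every $b\in B$ and every non-flavour class $\gamma$,
\begin{equation}\label{eq:main}
\Omega_b(\gamma)=\varepsilon+\sum_{b'}\ \sum_{[d]=\gamma,\ |d|\ge2}\DT_d(Q_{b'}).
\end{equation}
Here $b'$ runs along the attractor line of $\gamma$ starting at $b$. We have $\varepsilon=1$ if this line ends at a nodal curve with vanishing cycle $\gamma$, and $\varepsilon=0$ otherwise. Finitely many terms are non-zero, they all have the same sign, and the recursion terminates.
\end{thm}

The sign is given by a quadratic refinement $\sigma:\Gamma\to\{\pm1\}$ of the pairing, defined in \S\ref{sec:curves}.

\begin{thm}[Theorem \ref{thm:sign}]\label{thm:C}
Let $\Sigma$ be any admissible curve and $\gamma$ a non-flavour class. If the active classes with the same phase as $\gamma$ pair trivially with each other, then $-\sigma(\gamma)\,\Omega(\gamma)$ is a non-negative integer.
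\end{thm}

This is far from evident in the networks, where webs are counted with signs. In \S\ref{sec:consequences} we deduce that the indices do not depend on the projection $\Sigma\to C$, and we determine which curves with generic poles are uncoupled.

We do not identify $\Omega$ with the invariants of a stability condition on a Fukaya category, and we do not address the free energy formula of \cite{IK}. Condition \eqref{eq:complete} excludes the simple poles of quadratic differentials allowed there. For flavour classes we only show that $\Omega(\gamma)$ is rational.

\subsection{Organization}
In \S\ref{sec:prelim} we collect facts on spectral curves, webs and stability data. In \S\ref{sec:networks} we construct the BPS structure, by a continuous induction on mass modelled on the Morse lemma for sheaves \cite{KaS}. In \S\ref{sec:computation} we compute the spectrum near a node and across a wall, and prove that attractor trees are finite. In \S\ref{sec:final} we derive \eqref{eq:main} and its consequences.

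\section{Spectral curves and stability data}\label{sec:prelim}

\subsection{Spectral curves}\label{sec:curves}
Let $\pi:\Sigma\to C$ be the projection, and $\overline\Sigma$ the compactification. The zeros of the discriminant are the \emph{turning points}, and $C^\circ\subset C$ is their complement. The pairing is normalized by $\langle x\text{-axis},y\text{-axis}\rangle=1$. We call $|Z|$ the \emph{mass} and $\arg Z$ the \emph{phase} of a class.

Since $C$ is open, $K_C^{\otimes N}$ has a nowhere vanishing smooth section $\psi$. The form $\psi/P'(\lambda)$ vanishes nowhere on $\Sigma$, so it defines winding numbers. By \cite{Joh} there is a unique map $\sigma:\Gamma\to\{\pm1\}$ with
\[
\sigma(\gamma+\gamma')=(-1)^{\langle\gamma,\gamma'\rangle}\sigma(\gamma)\sigma(\gamma')
\]
which equals $(-1)^{w+1}$ on a simple closed curve of winding number $w$. It is constant in families. Near a node the form is asymptotic to a multiple of $d\zeta/\zeta$, so $\sigma(\delta)=-1$ for every vanishing cycle $\delta$.

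\subsection{Structure of Coulomb branches}\label{sec:coulomb}
Let $D$ be an effective divisor with support $X\setminus C$. The space
\[
\cB_D=\bigoplus_{k=1}^N H^0\bigl(X,K(D)^{\otimes k}\bigr)
\]
parametrizes curves $\overline\Sigma$ in the total space of $K(D)$. Let $\cB_D'$ be the open set of curves which are \'etale over $D$; these satisfy \eqref{eq:complete}. We always assume that $N\deg D\ge4$, and that $\cB_D'$ contains a smooth connected curve, whose genus we denote by $g$.

A \emph{Coulomb branch} $B\subset\cB_D'$ is a coset of $\bigoplus_k H^0(K(D)^{\otimes k}(-D))$. We write $B^\circ$ for its admissible locus. Put $E=\pi^*D$. At a smooth curve, the variation $\dot\lambda$ of the sheets gives the standard identifications
\begin{equation}\label{eq:tangent}
T\cB_D=H^0(\overline\Sigma,K(E)),\qquad TB=H^0(\overline\Sigma,K).
\end{equation}
In particular, Coulomb branches depend on $\deg E-1$ parameters.

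We call a curve \emph{ordinary nodal} if it has exactly one node, the discriminant has a double zero under the node, and its other zeros are simple. For an irreducible curve let $\tilde g$ be the geometric genus, and let $t$ be the sum over the singular points of the number of branches minus one.

\begin{lemm}\label{lem:strata}
Outside a countable union of proper subvarieties, Coulomb branches have the following properties.
\begin{enumerate}[(a)]
\item No non-zero flavour class has $Z=0$, and all curves in $B$ are irreducible.
\item $B\setminus B^\circ$ is a finite union of smooth strata $S$. Each of them either consists of ordinary nodal curves, or satisfies
\begin{equation}\label{eq:deep}
2\dim_{\mathbb C}S+2\le 2\tilde g+t .
\end{equation}
\end{enumerate}
\end{lemm}

We call such Coulomb branches \emph{general}.

\begin{proof}
By \eqref{eq:tangent} the residues of $\lambda$ are subject only to the residue theorem. This gives the first part of (a). A proper component of a curve would give a further relation among the residues, so the second part follows.

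For (b) we use the classical dimension count for Severi varieties \cite[\S3B]{HaM}. Stratify the irreducible curves in $\cB'_D$ by the type of their singularities and ramification. At a general point of a stratum, $\eta=\dot\lambda$ embeds the tangent space into $H^0(\tilde\Sigma,K(E))$, where $\tilde\Sigma$ is the normalization. This space has dimension $\tilde g+\deg E-1$. Since $\deg E\ge4$, it surjects onto the sections over any effective divisor of degree at most $3$.

The form $\eta$ is the contraction of the symplectic form with the velocity of the curve. Hence each of the following features, if it persists along the stratum, imposes a non-trivial linear condition on the restriction of $\eta$ to the indicated divisor.
\begin{itemize}
\item A non-immersed point $q$ (divisor $q$).
\item Two tangent branches ($q_1+q_2$), or three branches through a point ($q_1+q_2+q_3$).
\item A ramification point of index at least $3$ on a smooth branch ($2q$).
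\item Two ramification points in one fibre ($q_1+q_2$).
\item A ramification point $q$ in the fibre of a node ($q+q_1+q_2$, where $q=q_1$ is allowed).
\end{itemize}
So a stratum meets a general $B$ in dimension at most $\tilde g$, and at most $\tilde g-1$ if one of these features is present. In the latter case \eqref{eq:deep} holds. Otherwise the curves have $t$ nodes and no other singularities. They are admissible if $t=0$ and ordinary nodal if $t=1$, and \eqref{eq:deep} holds if $t\ge2$.
\end{proof}

\subsection{Webs}
An \emph{$ij$-trajectory} of phase $\vt$ is an oriented arc in $C$ along which $e^{-i\vt}(\lambda_j-\lambda_i)$ is positive. Its \emph{lift} is its copy on sheet $j$ minus its copy on sheet $i$. A \emph{finite web} is a finite collection of compact trajectories of the same phase, with repetitions allowed, whose total lift is either closed or has boundary $x^{(j)}-x^{(i)}$ in a single fibre. We say that the web \emph{carries} the homology class of this lift. The mass of that class is the sum of the integrals of $|\lambda_j-\lambda_i|$ over the trajectories.

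\begin{lemm}\label{lem:support}
Let $\Sigma_0$ be a member of an admissible family, or any member of a Coulomb branch. Let $\Delta\subset C$ be a union of small discs about the zeros of its discriminant. For a nearby smooth member $\Sigma$, let $V\subset\Gamma_\Q$ be spanned by the cycles in $\pi^{-1}(\Delta)$. There is a constant $\kappa$, independent of $\Sigma$, such that
\[
\|\gamma \bmod V\|\le \kappa\,|Z(\gamma)|
\]
for every $\gamma\in\Gamma$ carried by a web. If $\Sigma_0$ is admissible then $V=0$, and near any point of $C$ only finitely many relative classes of bounded mass are carried by webs.
\end{lemm}

\begin{proof}
Collapsing each component of $\pi^{-1}(\Delta)$ to a point gives a space independent of $\Sigma$. So a basis of $(\Gamma_\Q/V)^*$ is represented by fixed closed $1$-forms $\eta$ which vanish over $\Delta$, and are multiples of $d\arg z$ on each end. By \eqref{eq:complete}, $|\eta_j-\eta_i|\le\kappa|\lambda_j-\lambda_i|$ everywhere. Integrate this along the web.
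\end{proof}

We measure distances on $C$ with the metric $\min_{i\ne j}|\lambda_i-\lambda_j|$. Let $C_R$ be the set of points within distance $R$ of a turning point. It is compact by \eqref{eq:complete}.

\subsection{Definition of stability data}
We use the formalism of \cite{KS08}, with a cutoff on the mass. Let $M$ be a manifold carrying a local system of lattices $\Lambda$, a local system of graded Lie algebras $\g=\bigoplus_{v\in\Lambda}\g_v$ over $\Q$, and continuously varying homomorphisms $Z_m:\Lambda_m\to\mathbb C$. Given elements $c_m(v)\in\g_v$, we say that $v$ \emph{occurs} at $m$ if $c_m(v)\ne0$. The \emph{ordered product} over a set of classes in a narrow sector has one factor $\exp\sum c_m(v)$ for each phase, with phases decreasing from left to right.

\begin{dfn}
A \emph{family of stability data below mass $R$} consists of elements $c_m(v)$, for $0<|Z_m(v)|<R$, such that near each $m_0\in M$:
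\begin{itemize}
\item[(F)] Only finitely many classes occur, and none of them has $Z_{m_0}(v)=0$.
\item[(W)] For each ray $\ell$, the ordered product at $m$ over the classes with $Z_{m_0}(v)\in\ell$ is independent of $m$, modulo classes with $|Z_{m_0}(v)|\ge R$.
\end{itemize}
A family \emph{up to mass $R$} is a family below $R+\epsilon$ for some $\epsilon>0$, where we may shrink $\epsilon$.
\end{dfn}

Condition (W), for all $R$, is the Kontsevich--Soibelman wall-crossing formula.

\begin{lemm}\label{lem:germ}
A germ at $m_0$ of a family up to mass $R$ is uniquely determined by its values at $m_0$, which may be any finite collection of elements of mass at most $R$. The difference $c_m(v)-c_{m_0}(v)$ is a combination of iterated brackets of two or more elements $c_{m_0}(v')$, where the $v'$ have the same phase as $v$ and sum to $v$.
\end{lemm}

\begin{proof}
In a graded nilpotent group, every element has a unique ordered factorization with respect to $Z_m$. It is found by induction on $|Z_{m_0}|$ from the Baker--Campbell--Hausdorff formula. Apply this to the factor of each ray at $m_0$.
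\end{proof}

\section{BPS structures and spectral networks}\label{sec:networks}

\subsection{Definition of network data}
For $x\in C^\circ$ let $\Lambda_x=H_1(\Sigma,\pi^{-1}(x);\Z)$ and $Z_x(v)=\int_v\lambda$. A \emph{soliton class} is a class $a$ with $\partial a=x^{(j)}-x^{(i)}$, $i\ne j$. It satisfies $dZ_x(a)=\lambda_j-\lambda_i$.

Signs are handled as in \cite{GMN12}. Choose a tangent direction at $x$ and lift it to each sheet. Let $\mathcal A_x$ be the $\Q$-algebra spanned by the relative homology classes, in the unit tangent bundle of $\Sigma$, going from one of these lifts to another. The product is composition, and adding a fibre changes the sign. These algebras form a local system on $C^\circ$. Each soliton class $a$ has a generator $X_a$, defined up to sign.

The diagonal part of $\mathcal A_x$ is $\bigoplus_i\cR e_i$, where $e_i$ is the idempotent of sheet $i$ and
\[
\cR=\bigoplus_{\gamma\in\Gamma}\Q X_\gamma,\qquad X_\gamma X_{\gamma'}=(-1)^{\langle\gamma,\gamma'\rangle}X_{\gamma+\gamma'} .
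\]
For a simple closed curve, $X_\gamma$ is minus its tangent lift.

For any $x\in C$ put $\cH_x=H_1(\Sigma\setminus\pi^{-1}(x),\Q)$. These are the stalks of a sheaf on $C$, with an exact sequence
\begin{equation}\label{eq:H}
0\to\pi_*\Q\to\cH\to\Gamma_\Q\to0 .
\end{equation}
The kernel is spanned by the small counterclockwise loops $o_i$ around the points $x^{(i)}$. Near the punctures the sequence is split by cycles lying in a fixed compact set.

For $x\in C^\circ$, the Lie algebra $\cR\otimes\cH_x$ acts on $\mathcal A_x$ by the derivations
\[
(X_\gamma\otimes L)(X_a)=\langle L,a\rangle X_\gamma X_a .
\]
The element $r\otimes o_i$ acts as the commutator with $re_i$. Let $\g_x$ be the quotient of $\mathcal A_x\rtimes(\cR\otimes\cH_x)$ by the ideal spanned by all $re_i-r\otimes o_i$. It is graded by $\Lambda_x$, with components $\Q X_a$ for soliton classes and $X_\gamma\otimes\cH_x$ for closed classes. Dividing by $\mathcal A_x$ gives a homomorphism
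\begin{equation}\label{eq:proj}
\g_x\to\cR\otimes\Gamma_\Q,\qquad c\mapsto\bar c .
\end{equation}

Let $p$ be a turning point, with local coordinate $x$, at which sheets $1$ and $2$ meet. There are two short soliton classes $\pm s$, with $Z_x(s)\sim \mathrm{const}\cdot x^{3/2}$. Lifting a counterclockwise loop around $p$ gives an element $\mathsf M\in\mathcal A_x$. On sheets $1,2$ it is a sum $\mathsf m_s+\mathsf m_{-s}$ of terms of classes $\pm s$, with square $-1$. On the other sheets it is the identity. Multiplying $2\times2$ matrices gives
\begin{equation}\label{eq:three}
(1+\mathsf m_{\pm s})(1+\mathsf m_{\mp s})(1+\mathsf m_{\pm s})=\mathsf M .
\end{equation}
The monodromy of $\g$ around $p$ is conjugation by $\mathsf M$. On $\cH_x$, for instance, both exchange $o_1$ and $o_2$ and fix $\cH_p=\{L:\langle L,s\rangle=0\}$.

\begin{dfn}\label{def:network}
\emph{Network data} below mass $R$ are a family of stability data $c_x(v)\in\g_x$ on $C^\circ$, below mass $R$, such that:
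\begin{itemize}
\item[(N1)] Near a turning point $p$ only finitely many classes occur. Those with $Z_p(v)=0$ are $\pm s$, and $c_x(\pm s)=\mathsf m_{\pm s}$.
\item[(N2)] Near the punctures only finitely many classes occur. They are closed, and $c_x(\gamma)\in X_\gamma\otimes\Gamma_\Q$.
\end{itemize}
\end{dfn}

These are the rules of Gaiotto--Moore--Neitzke. Condition (W) is their $2d$-$4d$ wall-crossing formula, the $c_x(a)$ are their soliton degeneracies, and (N1) is their condition at a branch point. See Remark \ref{rem:gmn} for the relation to path lifting.

\subsection{Local structure}
Near a turning point $p$, group the classes into cosets $\bar v\in\Lambda_x/\Z s$, and put $\g_{\bar v}=\bigoplus_k\g_{v+ks}$. The limit $Z_p(v)$ depends only on $\bar v$. There are three types of coset:
\begin{itemize}
\item a \emph{singlet} is one soliton class, involving neither of the sheets $1,2$;
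\item a \emph{doublet} is two soliton classes, joining sheets $1$ and $2$ to a third sheet;
\item a \emph{closed} coset is $\{\gamma-s,\gamma,\gamma+s\}$, with $\g_{\bar v}=X_\gamma\otimes(\mathfrak{sl}_2\oplus\cH_p)$.
\end{itemize}

For a ray $\ell$, take a thin sector $W$ around it, and a point $x$ near $p$ with $\pm Z_x(s)\notin W$. Let $A$ be the ordered product at $x$ over the classes with $Z_p(v)\in\ell$. We call the components $c_p(\bar v)\in\g_{\bar v}$ of $\log A$ the \emph{values at $p$}.

\begin{lemm}\label{lem:turning}
A germ at $p$ of network data up to mass $R$ is uniquely determined by its values at $p$, which may be any finite collection with $0<|Z_p|\le R$. Apart from $c_x(\pm s)$, each $c_x(v)$ is a combination of iterated brackets of the $\mathsf m_{\pm s}$ with components of values $c_p(\bar v')$, where the $\bar v'$ have the same phase as $\bar v$ and sum to $\bar v$.
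\end{lemm}

\begin{proof}
As $x$ turns once around $p$, the rays of $\pm s$ pass through $W$ three times, with alternating signs. Let $S_0,S_1,S_2$ be the corresponding factors $1+\mathsf m_{\pm s}$. By (W), the ordered product over $W$ changes only when one of these rays enters or leaves. So it takes the successive values
\[
A_0=A,\quad A_0S_0=S_0A_1,\quad A_1,\quad A_1S_1=S_1A_2,\quad\dots
\]
Ordered factorization recovers all $c_x(v)$ from $A$. Conversely, it defines a family on the universal cover of the punctured disc for any $A$. By \eqref{eq:three} we have $A_3=\mathsf M^{-1}A\mathsf M$, so this family is single valued.
\end{proof}

Suppose $v$ has phase $\vt$ at $x_0\in C$. A trajectory \emph{arrives in class $v$} if it has phase $\vt$, ends at $x_0$, and is of the type of the soliton class $v$. At a turning point we allow any soliton class in the coset $\bar v$. We call $v$ \emph{decomposable} at $x_0$ if it is a sum of two or more classes of phase $\vt$ occurring at $x_0$.

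\begin{lemm}\label{lem:morse}
Let $c$ be network data below mass $R$, and $x_0\in C$. The germ of $c$ at $x_0$ extends up to mass $R$, and the extensions form a torsor under $\bigoplus_{|Z(\gamma)|=R}X_\gamma\otimes\cH_{x_0}$.

Suppose that $v$ has mass $R$ at $x_0$, is not decomposable, and that $c$ vanishes on all trajectories arriving in class $v$. Then the value at $x_0$ of any extension in class $v$ lies in $X_v\otimes\cH_{x_0}$ if $v$ is closed, and is zero otherwise.
\end{lemm}

\begin{proof}
By Lemmas \ref{lem:germ} and \ref{lem:turning}, there is a germ $c'$ up to mass $R$ with the same values as $c$ in masses less than $R$, and with value zero in mass $R$. Consider $d=c-c'$ in a class $v$ of mass $R$ at $x_0$. It is defined on the region $|Z_x(v)|<R$. We have to cancel $d$ by changing the value of $c'$ by some element $\xi$.

If $x_0\in C^\circ$, then $d(v)$ is locally constant by Lemma \ref{lem:germ}. For a closed class the region is empty, and $\xi$ is arbitrary. For a soliton class $dZ_x(v)\neq0$,so the region is connected near $x_0$ and contains the arriving trajectory. Thus $\xi$ is unique, and equals the value of $d$ on that trajectory.

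Now let $x_0=p$ be a turning point. By (W), $d(v)$ is locally constant except on the three curves where $v$ has the same phase as one of $\pm s$, say $s$. There it jumps by brackets of $\mathsf m_s$ with $d(v-s)$ and $d(v-2s)$, and these classes have smaller mass. The same holds for the change $d_\xi$ in $c'$ produced by $\xi\in\g_{\bar v}$. Singlets are treated as before.

For a doublet, both members have $Z_x=Z_p+kx+O(x^{3/2})$ with the same $k\ne0$. On a small circle the two regions are therefore overlapping arcs, and $d$ is determined by its value at one common point. This value is $d_\xi$ for a unique $\xi$. The two arriving trajectories are tangent at $p$, so at most one jump curve meets or separates them. The jump is triangular, so $\xi=0$ if $d$ vanishes on both trajectories.

For a closed coset, $Z_x(\gamma\pm s)=Z(\gamma)\pm Z_x(s)$. So the region consists of three sectors, around the three arriving trajectories. In each sector $d$ is constant, since the class in question is the lightest one in its coset. The three values of $d_\xi$ are, up to non-zero factors, the trace pairings of the $\mathfrak{sl}_2$-part of $\xi$ with
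\[
\mathsf m_s,\qquad (1+\mathsf m_s)\,\mathsf m_{-s}\,(1+\mathsf m_s)^{-1},\qquad \mathsf m_{-s}.
\]
These form a basis of $\mathfrak{sl}_2$. Hence $\xi$ exists and is unique modulo $X_\gamma\otimes\cH_p$, and it lies in $X_\gamma\otimes\cH_p$ if the three values vanish.

Finally, if $v$ is not decomposable then $c'$ vanishes in class $v$, so that $d=c$ in this class. The second statement follows.
\end{proof}

\subsection{Construction of network data}
The global input is Poincar\'e duality. Represent $L\in\Gamma_\Q$ by a cycle. It defines an element of $\cH_x$ for $x$ off its projection, which jumps by $\pm o_i$ when $x^{(i)}$ crosses the cycle. So the connecting map of \eqref{eq:H} is, up to sign, the duality isomorphism
\begin{equation}\label{eq:PD}
\Gamma_\Q\xrightarrow{\ \sim\ }H^1_c(\Sigma,\Q)=H^1_c(C,\pi_*\Q).
\end{equation}
Also $H^0_c(\Sigma,\Q)=0$. In particular, a global section of $\cH$ which lies in $\Gamma_\Q$ near the punctures is zero.

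\begin{lemm}\label{lem:web}
For network data below mass $R$, every class $v$ that occurs is carried by a finite web contained in $C_{|Z(v)|}$.
\end{lemm}

\begin{proof}
Fix a phase $\vt$. By (F), (N1), (N2) and real analyticity, the points at which a soliton class of phase $\vt$ occurs lie on a finite graph whose edges are trajectories. Subdivide it so that the turning points are vertices, and the data of phase $\vt$ are constant along each edge. The classes of phase $\vt$ occurring at vertices, together with the closed ones, have finitely many masses. We show by induction on these masses that each such class is carried by a web, every component of which contains a turning point.

A decomposable class is carried by a union of lighter webs. Suppose that $c$ is non-zero on an edge arriving in class $v$. By Lemmas \ref{lem:germ} and \ref{lem:turning}, the class on that edge is a sum of classes occurring at its initial vertex and of short classes $\pm s$. We then add the edge to their webs. By Lemma \ref{lem:morse}, the only remaining possibility is a closed class $\gamma$ for which neither case holds at any point. Then $c_x(\gamma)$ is a global section of $X_\gamma\otimes\cH$, and so vanishes.
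\end{proof}

\begin{prop}\label{prop:exist}
For an admissible curve and any $R$, network data below mass $R$ exist and are unique. In an admissible family they form a family of stability data jointly in $x$ and the parameters.
\end{prop}

\begin{proof}
For small $R$, the classes $\pm s$ alone form network data. By compactness, any network data reduce to these below some positive mass. We continue in $R$ in three steps.

\emph{Passing to a limit.} Suppose the data exist and are unique below every $R'<R$. By Lemmas \ref{lem:web} and \ref{lem:support}, their union satisfies the finiteness conditions below $R$.

\emph{From below $R$ to up to $R$.} By Lemma \ref{lem:morse}, the local extensions form an $\cH$-torsor for each closed class $\gamma$ of mass $R$. Periods of closed classes do not depend on $x$, so $\bar c_x(\gamma)$ is constant for every local extension. The extensions with $\bar c(\gamma)=X_\gamma\otimes L$ form a torsor under $\pi_*\Q$, which is trivialized near the punctures by (N2). Its class in $H_c^1(\Sigma,\Q)$ is an affine function of $L$, with linear part \eqref{eq:PD}. So exactly one $L$ admits a global section, and that section is unique. For all but finitely many $\gamma$, the class is nowhere decomposable and nothing arrives in it, so the section is zero.

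\emph{From up to $R$ to below $R+\epsilon$.} The germs glue by their uniqueness. One $\epsilon$ works everywhere, since the data are constant in $x$ outside a compact set.

This proves existence and uniqueness for all $R$. The proofs of Lemmas \ref{lem:germ} and \ref{lem:turning} apply equally when the curve varies. Near the punctures they preserve the subalgebra $\cR\otimes\Gamma_\Q$. So the data up to mass $R$ extend to a family over $C^\circ$ times a neighbourhood of a given parameter. For each parameter value this family gives network data, hence the unique ones.
\end{proof}

\begin{rem}\label{rem:local}
The proof uses only that $C$ is an open Riemann surface of finite topological type, on which $C_{R'}$ is compact for some $R'>R$. Suppose that $C_{R'}$ lies in a disjoint union of open subsurfaces. Then the data below mass $R$ are the sum of the data of these subsurfaces, each extended outside itself by its closed part. Indeed the summands commute, so their sum satisfies Definition \ref{def:network}.
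\end{rem}

\begin{rem}\label{rem:gmn}
For a general phase $\vt$, the graph in Lemma \ref{lem:web} with its labels $c_x(a)$ is the spectral network of phase $\vt$, truncated at mass $R$. Let $F_\vt(\wp)$ be the lift of a path $\wp$ from $x$ to $y$, with a factor $\exp(\pm\sum c(a))$ inserted at each crossing of the network. Let $A$ be the ordered product over a sector with boundary phases $\vt>\vt'$. With the signs fixed by the direction of crossing, (W) gives
\[
A(y)\,F_{\vt'}(\wp)=F_{\vt}(\wp)\,A(x).
\]
For a small loop, choose $\vt'$ so that the loop meets no walls of that phase other than those of $\pm s$. Then $F_{\vt'}=1$, using \eqref{eq:three}, and so $F_\vt=1$. Thus $F_\vt$ is homotopy invariant. For a thin sector around a critical phase, the displayed equation is the $\mathcal K$-wall formula of \cite{GMN12}, which defines the BPS indices there.
\end{rem}

\subsection{BPS indices}
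Put $Y_\gamma=X_\gamma\otimes\gamma$. These elements span the Lie algebra of \cite{KS08}:
\[
[Y_\gamma,Y_{\gamma'}]=(-1)^{\langle\gamma,\gamma'\rangle}\langle\gamma,\gamma'\rangle\, Y_{\gamma+\gamma'} .
\]

\begin{lemm}\label{lem:cycle}
Let $\gamma$ have phase $\vt$, and write $\bar c(\gamma)=X_\gamma\otimes L$. Then $c_x(\gamma)$ is the class of a cycle representing $L$, which is a linear combination of lifts of trajectories of phase $\vt$.
\end{lemm}

\begin{proof}
The section $c_x(\gamma)$ is locally constant off the graph of Lemma \ref{lem:web}. Fix an edge, and consider the subalgebra spanned by classes having phase $\vt$ along it. Its soliton classes, together with the elements $X_{\gamma'}\otimes(o_i-o_j)$ for the corresponding pairs $ij$, span an ideal. Modulo this ideal only closed classes remain, and nothing jumps. So the jump across the edge is a combination of the $o_i-o_j$ for which the edge is an $ij$-trajectory. The jumps define a cycle on $\Sigma$, because locally they are the coboundary of a function. The section of $\cH$ defined by this cycle has the same jumps as $c_x(\gamma)$. The difference is a global section, hence zero.
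\end{proof}

\begin{lemm}\label{lem:approx}
Let $\Sigma$ be admissible and $R>0$. There are a divisor $D$ and a neighbourhood $U$ of $\Sigma$ in $\cB_D$ with the following properties.
\begin{enumerate}[(a)]
\item $\Gamma$ embeds in the homology of the curves in $U$, and no non-zero element of $\Gamma_\R$ has identically vanishing period on $U$.
\item The data of $\Sigma$ below mass $R$ extend to a family $c^{\rm in}$ over $U$, in which all closed classes lie in $\Gamma$.
\item For admissible $\Sigma'\in U$, and every non-flavour $\gamma\in\Gamma$ of mass less than $R$, the data of $\Sigma'$ in class $\gamma$ are $c^{\rm in}(\gamma)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Take $D$ so large that $\Sigma\in\cB_D$, $N\deg D\geq4$, and $K(D)$ is very ample. Remove small discs about the punctures to get a surface $C'$ containing $C_{R+1}$. Over $C'$, nearby curves are topologically the same as $\Sigma$. Each component of the rest of a nearby curve is non-compact, so $\Gamma$ embeds. By \eqref{eq:tangent} the derivatives of periods include all periods of logarithmic forms, and these separate real classes. This proves (a). For (b), apply Proposition \ref{prop:exist} to $C'$.

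By \eqref{eq:complete}, any new turning points of $\Sigma'$ lie at distance more than $R+1$ from $C'$ when $U$ is small. So Remark \ref{rem:local} applies. The classes contributed from outside $C'$ pair trivially with $\Gamma$, which gives (c).
\end{proof}

\begin{thm}\label{thm:bps}
For an admissible curve there are unique rational numbers $\Omega(\gamma)$ with
\[
\bar c(\gamma)=-\sum_{n\mid\gamma}\frac{\Omega(\gamma/n)}{n^2}\,Y_\gamma .
\]
The triple $(\Gamma,Z,\Omega)$ is a BPS structure, and active classes are carried by finite webs. In admissible families, $\Omega$ satisfies the wall-crossing formula.
\end{thm}

\begin{proof}
Use the family $c^{\rm in}$ of Lemma \ref{lem:approx}. Near a general point of $U$, non-proportional classes that occur have distinct phases, so $\bar c(\gamma)=X_\gamma\otimes L$ is constant. By Lemma \ref{lem:cycle}, the holomorphic function $Z(L)/Z(\gamma)$ is real, hence constant. By Lemma \ref{lem:approx}(a), $L$ is proportional to $\gamma$. The $Y_\gamma$ span a subalgebra, so by (W) the same holds at $\Sigma$ itself. This defines $\Omega$.

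An active class is a multiple of a class that occurs. So it is carried by a web, and Lemma \ref{lem:support} gives the support property. Sending a path to minus its reverse, and $X_\gamma\otimes L$ to $-X_{-\gamma}\otimes L$, is an automorphism of $\g_x$. It negates the grading, exchanges $\mathsf m_{\pm s}$, and sends $Y_\gamma$ to $Y_{-\gamma}$. Uniqueness now gives $\Omega(-\gamma)=\Omega(\gamma)$. The last statement follows from Proposition \ref{prop:exist} and \eqref{eq:proj}.
\end{proof}

\section{Computation of the BPS spectrum}\label{sec:computation}

\subsection{Simplest example: a node}
The following calculation is classical \cite{GMN12,HM}. We include it to fix the signs.

\begin{lemm}\label{lem:weber}
For an admissible curve near an ordinary nodal curve, the only active classes of small mass are the vanishing cycles $\pm\delta$, and $\Omega(\pm\delta)=1$.
\end{lemm}

\begin{proof}
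By Remark \ref{rem:local} we may work with two sheets over a disc, on which $(\lambda_1-\lambda_2)^2$ is close to a rescaling of $(1-x^2)dx^2$. The closed classes are the multiples of $\delta$. Normalize $Z(\delta)>0$, so that $\delta$ lifts the saddle trajectory, running to the right on sheet $1$.

Geodesics of a quadratic differential on a disc are determined by their endpoints \cite{St}. So, for $x$ close to the saddle, the only soliton classes with phase close to $0$ that occur are the two direct ones. They are $a$, from sheet $2$ to sheet $1$ through the left turning point, and $a'=\delta-a$. Their values $\alpha,\beta$ are entries of the two elements $\mathsf M$. Their product is the lift of a loop around both turning points with constant tangent direction, which is $X_\delta$.

Above the saddle, $\arg Z(a)>0>\arg Z(a')$. So (W) reads
\[
(1+\alpha)\,\mathcal K^+(1+\beta)=(1+\beta)\,\mathcal K^-(1+\alpha),
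\]
where $\mathcal K^\pm$ are the factors of the classes $n\delta$ above and below the saddle. Splitting off their common part, which commutes with $\alpha$ and $\beta$, this is an equation between $2\times2$ matrices with $\mathcal K^\pm$ diagonal. It gives
\[
\log\mathcal K^+-\log\mathcal K^-=\log(1-X_\delta)\otimes(o_1-o_2).
\]
The other trajectories of phase $0$ carry only outgoing solitons, and cause no jump. The cycle $\delta$ has jump $o_1-o_2$. Hence $\sum_n\bar c(n\delta)=\log(1-X_\delta)\otimes\delta=-\sum_n Y_{n\delta}/n^2$.
\end{proof}

\subsection{Crossing a wall}\label{sec:wall}
Suppose that at $b'$ the classes of phase $\vt$ generate a rank two lattice with non-zero pairing. The \emph{inner side} of the wall is the one where $\langle\gamma_1,\gamma_2\rangle>0$ implies $\arg Z(\gamma_1)>\arg Z(\gamma_2)$. Write $\Omega^-$ and $\Omega^+$ for the indices on the inner and outer sides. We say that an index $\Omega(\gamma)$ is \emph{positive} if $-\sigma(\gamma)\Omega(\gamma)\in\Z_{\ge0}$.

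Fix $\gamma$ of phase $\vt$. Its \emph{constituents} are the classes appearing when $\gamma$ is written as a sum of inner active classes of phase $\vt$, not all proportional. There are finitely many. Suppose their inner indices are positive. We define a quiver $Q_{b'}$ as follows.
\begin{itemize}
\item There are $|\Omega^-(\gamma')|$ vertices for each constituent $\gamma'$.
\item Such a vertex has no loop if $\sigma(\gamma')=-1$, and one loop if $\sigma(\gamma')=1$.
\item Two vertices are joined by $|\langle\gamma',\gamma''\rangle|$ arrows. They are oriented so that, on the inner side, every stable representation is supported at a single vertex.
\end{itemize}
Let $\DT_d(Q_{b'})$ be the numerical Donaldson--Thomas invariants, with zero potential, for the central charge on the outer side.

\begin{lemm}\label{lem:wall}
Under these assumptions,
\[
\Omega^+(\gamma)-\Omega^-(\gamma)=\sum_{[d]=\gamma,\ |d|\ge2}\DT_d(Q_{b'}),
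\]
and each term lies in $-\sigma(\gamma)\Z_{\ge0}$.
\end{lemm}

\begin{proof}
This is the argument of Davison--Mandel \cite{DMa}. We use the following facts about a finite quiver with Euler form $\chi$, and a central charge for which dimension vectors of equal phase have zero skew pairing \cite{KS08,MR,DMe}. The invariants $\DT_d$ satisfy the wall-crossing formula. Moreover $(-1)^{1-\chi(d,d)}\DT_d$ is the total dimension of an intersection cohomology group, or zero.

On the inner side, the only non-zero invariants are $1$ for a vertex without a loop and $-1$ for a vertex with a loop. They reproduce $\Omega^-$. The orientations agree with ours: if $k=\langle\gamma_1,\gamma_2\rangle>0$ for two vertices without loops, the bracket $[Y_{\gamma_1},Y_{\gamma_2}]$ contributes $(-1)^{k-1}k$ on the outer side, which is the invariant of $\mathbb P^{k-1}$. So the two wall-crossing formulas coincide. Finally $(-1)^{\chi(d,d)}=\sigma([d])$, since both sides are quadratic refinements with the same values on vertices.
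\end{proof}

\subsection{Attractor lines}
Let $B$ be a general Coulomb branch with $g\ge1$. Fix a phase $\vt$, and put
\[
p_b=\Im(e^{-i\vt}Z_b)\in\operatorname{Hom}(\Gamma,\R),\qquad \Gamma_b^\vt=\{\gamma\in\Gamma: p_b(\gamma)=0\}.
\]
Periods of flavour classes are constant on $B$. We exclude the countably many $\vt$ for which $p$ vanishes on a non-zero flavour class. By \eqref{eq:tangent}, $b\mapsto p_b$ is a local diffeomorphism to an affine space of real dimension $2g$.

A \emph{state} is a pair $(b,\gamma)$ with $b\in B^\circ$ and $Z_b(\gamma)\in e^{i\vt}\R_{>0}$. The states form a manifold of dimension $2g-1$. The \emph{attractor line} of a state is the maximal path of states with
\begin{equation}\label{eq:flow}
\frac{d}{dT}\,p(\gamma')=-\langle\gamma,\gamma'\rangle\qquad(\gamma'\in\Gamma).
\end{equation}
By the Riemann bilinear relations, the mass of $\gamma$ strictly decreases along it. Suppose that $\gamma=k_1\gamma_1+k_2\gamma_2$ with $k_1,k_2\in\Q$, where $\gamma_1$ and $\gamma_2$ have phase $\vt$ at a point of the line. At that point
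\[
\frac{d}{dT}\Im\bigl(Z(\gamma_1)\overline{Z(\gamma_2)}\bigr)=\langle\gamma_1,\gamma_2\rangle\,|Z(\gamma)| .
\]
So attractor lines cross walls from the outer side to the inner side.

The next estimate prevents escape to infinity. It is here that integrality of $\gamma$ is used. Put $|b|=\max_k\|\varphi_k\|^{1/k}$.

\begin{lemm}\label{lem:bloch}
Parametrize an attractor line by the mass of $\gamma$. Then $\|\dot\varphi_k\|\le \kappa(1+|b|)^{k-1}$, where $\kappa$ depends only on $B$.
\end{lemm}

\begin{proof}
First use the parameter $T$, and let $w$ be a primitive of the holomorphic form $e^{-i\vt}d\lambda/dT$. By \eqref{eq:flow}, $\Im w$ is a map $\overline\Sigma\to\R/\Z$, whose regular level sets are homologous to $\pm\gamma$. Each of them therefore has total $|dw|$-length $\mu=|dZ(\gamma)/dT|$.

Consider a unit coordinate disc embedded in $\overline\Sigma$. By Bloch's theorem, $w$ maps a subdomain of it bijectively onto a round disc of radius at least $|w'(0)|/12$. Almost every horizontal chord of that disc is embedded in a regular level set. Hence $|w'(0)|\le6\mu$. In the mass parameter, this bounds $\dot\lambda$ by an absolute constant at the centre of every embedded unit disc.

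The number of turning points is bounded. So a fixed coordinate disc in $C$ contains a subdisc of definite size without turning points. On half of this subdisc we get $|\dot\lambda_i|\le\mathrm{const}$, and so $|\dot\varphi_k|\le\mathrm{const}\cdot(1+|b|)^{k-1}$. The supremum norms on such subdiscs are uniformly equivalent on the finite dimensional space $H^0(K(D)^{\otimes k})$.
\end{proof}

\subsection{Main step: finiteness of attractor trees}
A \emph{chain} is a finite or infinite sequence of segments of attractor lines, each beginning where the previous one ends. At a \emph{break}, the class $\gamma$ is either kept or replaced by a lighter class of phase $\vt$. A chain is \emph{active} if its class is active inside each segment, the index of $\gamma$ jumps at each break, and the new class is $\gamma$ or one of its constituents.

\begin{prop}\label{prop:finite}
For all but countably many $\vt$, every chain starting from almost every state has the following properties.
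\begin{enumerate}[(a)]
\item At each point, $\Gamma^\vt_b$ has rank one, or has rank two and non-zero pairing.
\item If the chain is active, it has finitely many breaks.
\item If the chain is active and does not stay in a compact subset of $B^\circ$, then it converges to an ordinary nodal curve, and its final class is the vanishing cycle.
\end{enumerate}
\end{prop}

\begin{proof}
Locally, the attractor lines of a class $\gamma$ form a manifold of dimension $2g-2$. We will discard countably many null sets of lines.

\emph{Step 1: walls.} Let $\gamma'$ be independent of $\gamma$. If $\langle\gamma,\gamma'\rangle=0$, then $p(\gamma')$ is constant on each line, and non-zero on almost all of them. The locus where $\Gamma_b^\vt$ has rank at least three has codimension two among states, so almost all lines avoid it. This proves (a) for the first segment.

If $\langle\gamma,\gamma'\rangle\ne0$, the locus $p(\gamma)=p(\gamma')=0$ is a transversal both for the lines of $\gamma$ and for those of $\gamma'$. So changing the class at a break is a local diffeomorphism between spaces of lines, and it pulls null sets back to null sets. There are countably many sequences of classes. Hence (a) holds, and \emph{any further null set of lines is avoided by all chains from almost every state}.

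\emph{Step 2: the limit.} Consider an active chain which violates (b), or does not stay in a compact subset of $B^\circ$. The mass decreases along it. By Lemma \ref{lem:bloch}, $|b|$ stays bounded, and the chain converges to some $b_\infty\in B$. Let $V$ be the space of Lemma \ref{lem:support} at $b_\infty$.

Near $b_\infty$, active classes outside $V$ have mass bounded below. When the class changes at a break, the mass lost is a sum of masses of active classes, and it tends to zero. So on some tail of the chain, \emph{the class is constant modulo $V$}.

If $b_\infty\in B^\circ$, then $V=0$ and the tail lies on one line. Only finitely many walls affect $\gamma$ near $b_\infty$, and the line crosses each at most once. This contradicts our choice of chain. So $b_\infty$ lies in a stratum $S$ of Lemma \ref{lem:strata}. Put $d=\dim_{\mathbb C}S$.

\emph{Step 3: strata satisfying \eqref{eq:deep}.} The orthogonal complement $V^\perp$ is spanned by the cycles that avoid the discs $\Delta$. Its periods are single valued and holomorphic near $b_\infty$. Modulo flavour classes, it has dimension $w=2\tilde g+t$. So $q=p|_{V^\perp}$ is an analytic map from a neighbourhood of $b_\infty$ to an affine space of dimension $w$.

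Let $\gamma$ be the first class of the tail. Its velocity $\dot q=-\langle\gamma,\cdot\rangle|_{V^\perp}$ depends only on $\gamma$ modulo $V$. Hence $q$ maps the \emph{whole tail} into one straight line, and this line meets $q(S)$. There are three cases.
\begin{itemize}
\item If $\gamma\notin V^\perp$, then $q$ is a submersion on the states of class $\gamma$. Our state maps into $q(S)+\R\dot q$, which has dimension at most $2d+1<w$.
\item If $\gamma\in V^\perp$ and $\dot q=0$, then $q$ is a submersion from the states to a hyperplane. Our state maps into $q(S)$, which has dimension at most $2d<w-1$.
\item If $\gamma\in V^\perp$ and $\dot q\neq0$, then $q$ is again a submersion to a hyperplane, and $\gamma\notin V$. By (a), no class in $V$ has phase $\vt$ along the line, so the class never changes. By Lemma \ref{lem:support} its limiting mass is non-zero. Thus $b_\infty$ lies in
\[
S_\gamma=\{b\in S: Z_b(\gamma)\in e^{i\vt}\R_{>0}\}.
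\]
The function $Z(\gamma)$ is holomorphic on $S$. If it is constant, we discard one value of $\vt$. So $\dim_\R S_\gamma\le2d-1$. Our state maps into $q(S_\gamma)+\R\dot q$, which has dimension at most $2d<w-1$.
\end{itemize}
In each case the first line of the tail belongs to a null set. Countably many neighbourhoods cover $S$, so Step 1 excludes such tails.

\emph{Step 4: ordinary nodal strata.} Here $V=\Q\delta$. If the class of the tail lies in $V$, then its mass tends to zero. By Lemma \ref{lem:weber} it is $\pm\delta$, and its index no longer jumps. This is the situation in (c).

Otherwise, $p(\delta)$ changes along the tail at the constant rate $-\langle\gamma,\delta\rangle$, and tends to $0$. The rate is non-zero by (a). So $p(\delta)$ does not vanish on the tail, and the class never changes. Moreover $Z(\delta)$ tends to zero within a half plane. By the Picard--Lefschetz formula, each period is a holomorphic function plus a multiple of $Z(\delta)\log Z(\delta)$. So all periods converge, and their limits are holomorphic functions on $S$. As before, $b_\infty\in S_\gamma$, and this set has dimension at most $2g-3$. The lines ending on it form a null set.
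\end{proof}

\section{Attractor flows and BPS spectrum}\label{sec:final}

\subsection{Formula for the BPS indices}
\begin{thm}\label{thm:attractor}
Let $B$ be a general Coulomb branch. For almost every $b\in B$, the indices of all non-flavour classes are positive and satisfy \eqref{eq:main}. The non-zero terms of this recursion form a finite tree, whose leaves are vanishing cycles of ordinary nodal curves.
\end{thm}

\begin{proof}
Call a state \emph{generic} if $\Gamma^\vt_b$ has rank one and Proposition \ref{prop:finite} holds for it. States inside the segments of a chain from a generic state are again generic, except at the walls.

Given an active generic state, follow its line to the first point where its index jumps. From there, continue with $\gamma$ if it is still active, and also with each of its constituents. Repeating this gives a tree with finite branching. By Proposition \ref{prop:finite}(b) and K\"onig's lemma, the tree is finite.

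An active line without jumps cannot stay in a compact subset of $B^\circ$. Indeed, there its mass would be bounded below while decreasing at a definite rate. By Proposition \ref{prop:finite}(c) it ends at a node, and its index is $1=-\sigma(\delta)$ by Lemma \ref{lem:weber}. Induction from the leaves, using Lemma \ref{lem:wall}, shows that the index of every generic state is positive.

Lemma \ref{lem:wall} therefore applies at every wall on the line of any generic state. It shows that $|\Omega(\gamma)|$ never increases along the line. In particular, once the index vanishes it stays zero, and all later terms in \eqref{eq:main} vanish. Summing the finitely many jumps gives \eqref{eq:main}.

Finally, let $\vt$ vary. For each non-flavour $\gamma$, the states for all $\vt$ fill out the set where $Z(\gamma)\neq0$. The exceptional sets in Proposition \ref{prop:finite} lie in countably many analytic images depending analytically on $\vt$. So Fubini's theorem gives the statement for almost every $b$.
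\end{proof}

\begin{thm}\label{thm:sign}
Let $\Sigma$ be any admissible curve and $\gamma$ a non-flavour class. If the active classes with the same phase as $\gamma$ pair trivially with each other, then $\Omega(\gamma)$ is positive.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:approx} with $R>|Z(\gamma)|$. By the hypothesis and Lemma \ref{lem:germ}, the index of $\gamma$ in the family $c^{\rm in}$ is constant near $\Sigma$. It equals the index of $\gamma$ for nearby admissible $\Sigma'\in\cB_D$. The curves to which Theorem \ref{thm:attractor} applies are dense in $\cB_D$, and $\sigma(\gamma)$ is the same for $\Sigma$ and $\Sigma'$.
\end{proof}

\subsection{Consequences}\label{sec:consequences}
Formula \eqref{eq:main} makes no reference to the base curve. This gives a counterpart, for BPS indices, of the symplectic invariance expected of the free energies in topological recursion.

\begin{cor}\label{cor:dual}
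Let $B_1,B_2$ be general Coulomb branches, possibly with different $X$, $D$ and $N$. Suppose that an isomorphism $B_1\to B_2$ matches the smooth curves, and lifts to an isomorphism of the families $\overline\Sigma$ compatible with $TB=H^0(\overline\Sigma,K)$. Then, over $B_1^\circ\cap B_2^\circ$, the active non-flavour classes correspond bijectively, preserving $Z$, $\Omega$ and the image in $H_1(\overline\Sigma,\Z)$.
\end{cor}

\begin{proof}
Match two classes if they have the same image in $H_1(\overline\Sigma,\Z)$ and the same period. By Lemma \ref{lem:strata}(a), a class has at most one match. Matching is additive, and is preserved under parallel transport because $dZ$ depends only on the image. Matched classes have the same attractor lines. Vanishing cycles are matched, since they are determined by the monodromy and by the vanishing of their periods. The two functions $\sigma$ agree on their span.

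Take a state which is generic for both families. Working up its tree in $B_1$ from the leaves, we see that $|\Omega_2|\ge|\Omega_1|$. Indeed, at each vertex the first quiver is a full subquiver of the second, and all terms of \eqref{eq:main} have the same sign. By symmetry the indices agree at generic states. They then agree everywhere by (W).
\end{proof}

\begin{cor}\label{cor:uncoupled}
For every admissible curve in $\cB'_D$, the active classes span the kernel of $\pi_*:H_1(\overline\Sigma,\Q)\to H_1(X,\Q)$. The BPS structure is uncoupled if and only if $\overline\Sigma$ and $X$ have the same genus.
\end{cor}

\begin{proof}
We first check that the span of the active classes is constant along any path of admissible curves. Given a subspace, consider the least mass of an active class outside it. By Lemma \ref{lem:germ}, the index of such a lightest class is locally constant. By the support property, which is uniform along the path, the logarithm of this least mass is locally Lipschitz with a uniform constant. So it is infinite either everywhere or nowhere.

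By Lemma \ref{lem:weber}, the span therefore contains all vanishing cycles. A general line in a general Coulomb branch meets the singular locus only in ordinary nodal curves, by Lemma \ref{lem:strata}. The total space of this pencil is birational to $T^*X$. By the global invariant cycle theorem \cite{Del}, the monodromy invariants in $H^1(\overline\Sigma,\Q)$ are exactly $\pi^*H^1(X,\Q)$. Hence the vanishing cycles span $\ker\pi_*$. Conversely, the lift of a web projects to zero. Finally, the pairing is non-degenerate on $\ker\pi_*$.
\end{proof}

For $X=\mathbb P^1$, and poles with distinct leading coefficients, this confirms the suggestion in \cite{IK} that uncoupledness is governed by the genus. It also shows that finite webs exist, and generate $\ker\pi_*$, for every such curve.

\subsection{A degree 3 example}
Take $X=\mathbb P^1$, $D=0+1+\infty$ and $N=3$. This gives the massive $E_6$ theory of Minahan and Nemeschansky. A general Coulomb branch is the pencil of plane cubics through nine points, three on each of three concurrent lines. The symplectic form has its poles on these lines.

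A quadratic transformation centred at one base point on each line preserves this configuration, and the symplectic form up to a constant that can be normalized to one. Together with the permutations of the points on each line, these transformations generate the action of the Weyl group of $E_6$ on the masses. They do not preserve the projection to $X$, so they give no relation between the spectral networks themselves.

By Corollary \ref{cor:dual}, the indices of non-flavour classes are nevertheless invariant under this Weyl group. By Theorem \ref{thm:sign} they are positive away from walls. These are the counterparts, for general masses and all charges, of the $E_6$ symmetry and the regular signs which Hollands--Neitzke \cite{HN} found by computation in the massless theory.

\end{document}
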